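\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\N{\mathbb N}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\dist{\mathrm{dist}}
\def\spec{\mathrm{sp}}
\def\re{\mathrm{Re}}
\def\bb{\mathbf b}

\title{\textbf{Nekhoroshev's estimates for aperiodic time-dependent perturbations: a necessary and sufficient condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider time-dependent analytic perturbations of a convex integrable Hamiltonian with at least two degrees of freedom. We prove that the actions are stable for an exponentially long time, under all perturbations whose time spectrum lies in a given compact set, if and only if this set satisfies Dirichlet's approximation theorem with a power rate. For systems driven by an ergodic stationary signal, we obtain a similar necessary and sufficient condition on the power spectrum. This answers a question of Bounemoura. We also characterize stability beyond all orders for trigonometric perturbations, and we find the optimal stability time for almost periodic perturbations.
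\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Fix $n\geq2$, write $\T^n=\R^n/(2\pi\Z)^n$, and let $D\subset\R^n$ be a non-empty bounded convex open set. We study Hamiltonians
\begin{equation}\label{Ham}\tag{H}
H(\theta,I,t)=h(I)+f(\theta,I,t),\quad (\theta,I)\in\T^n\times D,\quad t\in\R,
\end{equation}
which are analytic in $(\theta,I)$, with $h$ convex and $f$ of size $\varepsilon$. When $f$ is independent of $t$, Nekhoroshev's theorem \cite{Nek77} provides $a,b>0$ such that, for small $\varepsilon$, every solution satisfies
\begin{equation}\label{nek}
\|I(t)-I(0)\|\leq\varepsilon^b,\quad |t|\leq\exp(\varepsilon^{-a}).
\end{equation}
This case is well understood. Any $a,b<1/(2n)$ are allowed (\cite{LN92}, \cite{Pos93}), and the time exponent has since been improved (\cite{BM11}, \cite{ZZ17}, \cite{YL26}) up to the limits set by examples of Arnold diffusion (\cite{Bes96}, \cite{Zha11}).

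For an arbitrary dependence on time, \eqref{nek} is false: a wave $\varepsilon\cos(\theta_1-\varphi(t))$ whose phase velocity slowly increases can trap a solution and carry it away. Stability is known for periodic perturbations, which reduce to the autonomous case, and for slowly varying ones (\cite{GZ92}, \cite{Bou13}, \cite{FW13}). Bounemoura \cite{Bou15} proved it for quasi-periodic perturbations with a Diophantine frequency vector. At the end of that paper he raised the question of an extension to perturbations whose Fourier transform in time is suitably localized. In the opposite direction, there are instability results for general recurrent forcing of systems which already have some hyperbolicity, such as \cite{GL17}. To our knowledge, no criterion was available to decide for which kinds of forcing \eqref{nek} holds.

We give such a criterion. It is expressed through the Bohr sets
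\[ B(T,\eta):=\{\sigma\in\R\;|\;\dist(T\sigma,2\pi\Z)\leq\eta\}. \]
Theorem~\ref{thm1} states that \eqref{nek} holds for all perturbations with time spectrum in a compact set $\Sigma$ if, and only if, there is $\kappa>0$ such that
\begin{equation}\label{dir}\tag{$\mathrm{Dir}_\kappa$}
\text{for all large $Q$, there is $T\in[1,Q]$ with }\ \Sigma\subset B(T,Q^{-\kappa}).
\end{equation}
For a finite set, \eqref{dir} is the conclusion of Dirichlet's theorem. In general it is a quantitative form of the notion of Dirichlet set in harmonic analysis \cite{Kah70}. The criterion involves neither $h$ nor $n$, and it contains no lower bound on small divisors. Theorem~\ref{thm2} is the corresponding statement for a given stationary signal, whose spectrum may be all of $\R$: the power spectrum has to be carried by these Bohr sets up to an exponentially small mass.

We also describe what remains when the criterion fails. For perturbations which are trigonometric polynomials in $\theta$, the actions are stable for times longer than any power of $1/\varepsilon$ if and only if $\Sigma$ does not generate the group $\R$ (Theorem~\ref{thm3}). For analytic almost periodic perturbations in which the $i$-th frequency has weight $i^\gamma$, the stability time is
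\[ \exp\left(c|\log\varepsilon|^{1+\gamma}\right), \]
and for almost all frequencies this is optimal up to the value of $c$ (Theorem~\ref{thm4}).

\subsection{Main results}

We write $\|\cdot\|$ for the Euclidean norm and $|k|=|k_1|+\cdots+|k_n|$. Fix $r_0,s_0>0$ and let $V_{r_0}D$ be the $r_0$-neighborhood of $D$ in $\C^n$. Throughout the paper, $h$ is real-analytic on $V_{r_0}D$ and, for some $0<m\leq M$,
\begin{equation}\label{convex}\tag{$m,M$}
\|\nabla^2h\|\leq M\ \text{ on }V_{r_0}D,\qquad \nabla^2h\geq m\,\mathrm{Id}\ \text{ on }V_{r_0}D\cap\R^n.
\end{equation}
A perturbation is a function $f=\sum_{k\in\Z^n}f_k(I,t)e^{ik\cdot\theta}$, real for real arguments, whose coefficients are continuous on $V_{r_0}D\times\R$ and holomorphic in $I$. We put
\[ |f|_s:=\sum_{k\in\Z^n}\sup|f_k|\,e^{|k|s}. \]
Solutions are always assumed to have $I(0)\in D$. In \S\ref{s41} we fix a constant $\rho_0>0$ which depends only on $h$ and $D$. We say that $H$ \emph{drifts in time} $\Theta$ if some solution satisfies $\|I(t)-I(0)\|>\rho_0$ for some $t\in[0,\Theta]$.

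The spectrum $\spec(v)$ of a bounded continuous function $v:\R\to\C$ is the support of its distributional Fourier transform, normalized so that $\spec(e^{i\sigma t})=\{\sigma\}$. We say that $f$ has spectrum in $\Sigma$ if all the functions $f_k(I,\cdot)$ do. The letter $\Sigma$, without an index, always denotes a compact symmetric subset of $\R$ containing $0$.

Let $a(\Sigma)$ be the supremum of those $a>0$ for which there is $b>0$ such that, for all small $\varepsilon$, the estimates \eqref{nek} hold for all solutions whenever $f$ has spectrum in $\Sigma$ and $|f|_{s_0}\leq\varepsilon$. Let $\kappa(\Sigma)$ be the supremum of those $\kappa>0$ for which \eqref{dir} holds. In both definitions $\sup\emptyset=0$.

\begin{theorem}\label{thm1}
Let $n\geq2$ and let $h$ satisfy \eqref{convex}. For every $\Sigma$,
\[ \frac{\min\{\kappa(\Sigma),1\}}{5(n+4)^2}\leq a(\Sigma)\leq\frac{\kappa(\Sigma)}2. \]
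In particular, Nekhoroshev's estimates hold for the perturbations with spectrum in $\Sigma$ if and only if $\kappa(\Sigma)>0$.
\end{theorem}

The condition is arithmetic and is not a matter of size. The countable set $\{0\}\cup\{\pm2^{-j}\;|\;j\geq0\}$ has $\kappa=0$, since for every $T\geq1$ some $T2^{-j}$ lies in $[1,2)$. On the other hand, the Cantor set
\begin{equation}\label{cantor}
\Big\{\sum_{j\geq1}\epsilon_j2^{-2^j}\;\Big|\;\epsilon_j\in\{-1,0,1\}\Big\}
\end{equation}
has $\kappa\geq1/2$, as one sees by taking $T=2\pi\,2^{2^j}$. It carries continuous measures, whose Fourier transforms are not almost periodic.

We turn to stationary forcing. Fix $s_1>0$ and consider the compact space of functions which are holomorphic and bounded by $1$ on $\{|\mathrm{Im}\,t|<s_1\}$, and real on $\R$. A \emph{stationary signal} is a random element $u$ of this space whose law is invariant and ergodic under translations. Its \emph{power spectrum} is the finite symmetric measure $\mathcal S$ defined by $\EE\,u(t)u(0)=\int e^{i\sigma t}d\mathcal S(\sigma)$. A \emph{perturbation of size $\varepsilon$ driven by $u$} is a finite or countable sum
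\begin{equation}\label{driven}
f(\theta,I,t)=\sum_if^i(\theta,I)\prod_{l=1}^{j_i}u(t-\tau_{i,l}),\qquad \sum_ie^{j_is_0}|f^i|_{s_0}\leq\varepsilon,
\end{equation}
where the real functions $f^i$, the degrees $j_i\geq0$ and the delays $\tau_{i,l}\in\R$ are not random. The relevant condition is that, for some $\kappa>0$,
\begin{equation}\label{dirS}\tag{$\mathrm{Dir}^{\mathcal S}_\kappa$}
\text{for all large $Q$, there is $T\in[1,Q]$ with }\ \mathcal S\big(\R\setminus B(T,Q^{-\kappa})\big)\leq\exp(-Q^\kappa).
\end{equation}

\begin{theorem}\label{thm2}
Let $n\geq2$, let $h$ satisfy \eqref{convex}, and let $u$ be a stationary signal.

(i) Assume that \eqref{dirS} holds for some $\kappa>0$. Then there are $a,b>0$ such that, for small $\varepsilon$ and any perturbation of size $\varepsilon$ driven by $u$, with probability at least $1-\exp(-\varepsilon^{-a})$ all solutions satisfy \eqref{nek}.

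(ii) Assume that it holds for no $\kappa>0$. Then for every $a>0$ there are arbitrarily small $\varepsilon$, and perturbations of size $\varepsilon$ driven by $u$, for which $H$ drifts in time $\exp(\varepsilon^{-a})$ with probability $1-O(\sqrt\varepsilon)$. These perturbations are finite sums with all $j_i\leq1$.
\end{theorem}

By Dirichlet's theorem, analytic quasi-periodic signals fall under (i). Condition \eqref{dirS} forces $\EE|u(T)-u(0)|^2\to0$ along a sequence $T\to\infty$, so every non-constant mixing signal falls under (ii). Weak mixing, however, is compatible with (i). Let $G$ be a stationary Gaussian process whose spectral measure is a continuous symmetric probability $\varsigma$ on the set \eqref{cantor}, and let $u$ be the convolution of $\sin G$ with a small multiple of $e^{-t^2}$. Then $u$ is weakly mixing and $\mathcal S\leq\sum_j\varsigma^{*j}/j!$, which gives \eqref{dirS} with $\kappa=1/5$.

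\subsection{Strategy of the proof and plan of the paper}

At order $j$ of perturbation theory, the resonances are given by $k\cdot\nabla h(I)\in j\Sigma$, where $j\Sigma=\Sigma+\cdots+\Sigma$ is the $j$-fold sumset. The proof rests on an alternative: either $\Sigma$ lies in a thin Bohr set, or its sumsets quickly become dense. We obtain it from Bogolyubov's Fourier argument in additive combinatorics (see \cite{TV06}).

In the first case we prove stability. The normal form follows the scheme of P\"oschel \cite{Pos93}, with convolutions in time in place of divisions. Since there is no finite-dimensional autonomous extension, we cannot confine the actions through conservation of energy as is done in \cite{Bou15}. We use a version of Nekhoroshev's original trapping argument \cite{Nek77} instead.

In the second case we construct drifting solutions, for every convex $h$. We start from a Hamiltonian of Arnold's type \cite{Arn64} and use the variational method of Bessi \cite{Bes96} (see also \cite{BBB03}). Two difficulties are specific to our problem. The first is that the frequencies we need belong to $j\Sigma$, with $j$ as large as a power of $1/\varepsilon$, while $f$ may only contain those of $\Sigma$. We produce them exactly by modulating the phase of one angle, a device related to the modulational diffusion of \cite{CLSV85}. The second is that nothing is known about near coincidences among these frequencies, so the Melnikov potential has no dominant harmonic and might suffer cancellations. We exclude them by choosing the coefficients at random.

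Section~\ref{s2} contains the geometry and the arithmetic, Section~\ref{s3} the stability estimates, and Section~\ref{s4} the construction of drifting solutions. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{s5}. Sections~\ref{s6} and~\ref{s7} contain the two further results, and Section~\ref{s8} some remarks.

The letters $c,C$ denote positive constants. In Sections~\ref{s3} and~\ref{s4} they depend only on $h,D,r_0,s_0$. Afterwards they may also depend on the data of the theorem being proved, but never on $\varepsilon$.

We use the following standard facts. One has $\spec(vw)\subset\overline{\spec(v)+\spec(w)}$, and the property of having spectrum in a given closed set passes to bounded pointwise limits. If $\psi$ is the Fourier transform of a finite measure, we write $\psi(D_t)$ for the convolution with this measure, so that $\psi(D_t)e^{i\sigma t}=\psi(\sigma)e^{i\sigma t}$. Then $\spec(\psi(D_t)v)\subset\spec(v)\cap\mathrm{supp}\,\psi$, and $\psi(D_t)v=v$ if $\psi=1$ near $\spec(v)$.

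\section{Geometry of resonances}\label{s2}

\subsection{Filtrations and resonant frequencies}

A \emph{filtration} is a sequence $\Sigma_0\subset\Sigma_1\subset\cdots$ of closed symmetric subsets of $\R$ containing $0$, such that $\Sigma_i+\Sigma_j\subset\Sigma_{i+j}$. Examples are $\Sigma_j=j\Sigma$ and $\Sigma_j=B(T,j\eta)$. Given a filtration and an integer $K\geq n+4$, let
\[ \Gamma_K:=\Big\{\frac1q\sum_{i=1}^np_i\sigma_i\;\Big|\;\sigma_i\in\Sigma_K,\ \ q,p_i\in\Z,\ \ 1\leq q\leq K^{2n},\ \ |p_i|\leq qK^{n-1}\Big\}. \]
This subset of the line controls resonances of all multiplicities. We denote by $\pi_V$ the orthogonal projection onto a subspace $V$.

\begin{lemma}\label{proj}
Let $k^1,\dots,k^d\in\Z^n$ be independent, with $|k^i|\leq K$, and let $V$ be their span. If $\dist(k^i\cdot\omega,\Sigma_K)\leq\beta$ for all $i$, then each coordinate of $\pi_V\omega$ is within $K^n\beta$ of $\Gamma_K$.
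\end{lemma}

\begin{proof}
Let $k^1_*,\dots,k^d_*$ be the dual basis in $V$, so that $\pi_V\omega=\sum_i(k^i\cdot\omega)k^i_*$. The Gram determinant $q$ of the $k^i$ is an integer in $[1,K^{2n}]$, and $qk^i_*\in\Z^n$ by Cramer's rule. The norm $\|k^i_*\|$ is the volume spanned by the $k^j$, $j\neq i$, divided by $\sqrt q$, so it is at most $K^{n-1}$. It remains to replace each $k^i\cdot\omega$ by a nearest point of $\Sigma_K$.
\end{proof}

\subsection{Separating scales}

We call numbers $\beta_1,\dots,\beta_{n+1}\in(0,1]$ \emph{separating} (at order $K$) if, for $1\leq d\leq n$, every closed interval of length $K^{-3}\beta_{d+1}$ contains a point at distance greater than $K^n\beta_d$ from $\Gamma_K$. As $0\in\Gamma_K$, this implies $\beta_d\leq\beta_{d+1}/2$.

\begin{lemma}\label{scales}
(a) Let $\Sigma_j=B(T,j\eta)$ with $T\geq1$ and $\eta=K^{-(n+4)^2}$. Then the numbers $\beta_d=K^{(n+4)(d-1)+1}\eta/T$ are separating, and $\beta_{n+1}\leq1/K$.

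(b) Assume that $\Sigma_K$ lies within $\beta$ of a set with at most $N$ points, where $N\geq K$. Then the numbers $\beta_d=N^{6n^2(d-1)}\beta$ are separating, provided $\beta_{n+1}\leq1$.

(c) If $\Gamma_K$ is compact with empty interior, there are separating numbers with any prescribed $\beta_{n+1}\in(0,1]$.
\end{lemma}

\begin{proof}
(a) The set $\Gamma_K$ lies within $K^n\beta_1$ of the points $2\pi p/(qT)$, $p\in\Z$, $1\leq q\leq K^{2n}$. Distinct points of this form are at least $2\pi K^{-4n}/T$ apart, whereas $K^n\beta_n=K^{-4n-19}/T$. So the closed $K^n\beta_d$-neighborhood of $\Gamma_K$ is contained in a union of well separated intervals of length $4K^n\beta_d$. This length is smaller than $K^{n+1}\beta_d=K^{-3}\beta_{d+1}$. Finally, $\beta_{n+1}=K^{-4n-15}/T$.

(b) There are at most $K^{3n^2+2n}$ choices of $(q,p_1,\dots,p_n)$, so $\Gamma_K$ lies within $K^n\beta$ of a set with at most $N^{3n^2+3n}$ points. Its closed $K^n\beta_d$-neighborhood has measure at most $4N^{3n^2+4n}\beta_d<K^{-3}\beta_{d+1}$.

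(c) Given $\beta_{d+1}$, the maximum of $\dist(\cdot,\Gamma_K)$ on $[x,x+K^{-3}\beta_{d+1}]$ is a positive continuous function of $x$ which tends to infinity with $|x|$. It has a positive minimum, and this allows us to choose $\beta_d$.
\end{proof}

\subsection{Sumsets and Bohr sets}

A set is \emph{$\delta$-dense} in an interval if every point of the interval is within $\delta$ of the set. We write $|A|$ for the Lebesgue measure of $A\subset\R$.

\begin{lemma}\label{alternative}
Let $0<\kappa<\kappa'$ and let $R\geq1$ be an integer. There is $C=C(\kappa,\kappa',R)$ such that, for $0<\delta\leq1/C$ and $L=\lfloor\delta^{-\kappa'}\rfloor$, every compact symmetric set $S\subset[-1/\delta,1/\delta]$ containing $0$ has one of the following properties:

(1) the sumset $LS$ is $\delta/2$-dense in $[-R,R]$;

(2) $S\subset B(T,C\delta^\kappa)$ for some $T\in[1,C/\delta]$.
\end{lemma}

\begin{proof}
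Let $\delta'=\delta/(8R)$ and consider the increasing sets $A_j=jS+[-\delta',\delta']$ for $\delta^{-\kappa}\leq j\leq L/(4R)$. Their measures lie between $2\delta'$ and $\delta^{-\kappa'-1}$. The range of $j$ contains a geometric progression of ratio $4$ with at least $c|\log\delta|$ terms. Hence there are $j_0$ and $4j_0$ in this range with $|A_{4j_0}|\leq\Delta|A_{j_0}|$, where $\Delta$ depends only on $\kappa,\kappa',R$. By the pigeonhole principle, there is $j\in[j_0,2j_0)$ with $|A_{j+1}\setminus A_j|\leq\Delta|A_{j_0}|/j_0$. The set $A=A_j$ then satisfies
\begin{equation}\label{doubling}
|A+A|\leq2\Delta|A|,\qquad |A\,\triangle\,(A+\sigma)|\leq2\Delta\delta^\kappa|A|\quad(\sigma\in S).
\end{equation}
The function $F(T)=\int_Ae^{iTx}dx$ is real and even. By the Plancherel formula and the Cauchy--Schwarz inequality,
\[ \int F^2=2\pi|A|,\qquad \int F^4=2\pi\int(1_A*1_A)^2\geq\frac{2\pi|A|^4}{|A+A|}\geq\frac{\pi|A|^3}\Delta. \]

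Suppose first that $F(T)^2\leq|A|^2/(8\Delta)$ for all $T\geq1$. Then the region $|T|\geq1$ carries at most a quarter of $\int F^4$. As $\cos1>1/2$, for $|x|\leq1$ we get
\[ 2\pi(1_A*1_A*1_A*1_A)(x)=\int F(T)^4\cos(xT)\,dT\geq\Big(\frac38-\frac14\Big)\int F^4>0. \]
So the sumset $4A$ contains $[-1,1]$. Adding $R$ copies of it gives (1).

Otherwise, $F(T)^2>|A|^2/(8\Delta)$ for some $T\geq1$. The set $A$ has at most $|A|/(2\delta')$ components, so $|F(T)|\leq|A|/(\delta'T)$ and therefore $T\leq C/\delta$. For $\sigma\in S$, \eqref{doubling} gives $|e^{iT\sigma}-1||F(T)|\leq2\Delta\delta^\kappa|A|$, and (2) follows.
\end{proof}

\section{Normal form and stability estimates}\label{s3}

Fix a filtration, a width $s\geq s_0/2$ and an integer $K\geq K_0$, where $K_0$ is a large constant depending only on $h,D,r_0,s_0$. Put $\Theta=e^{Ks/4}$ and $\omega(I)=\nabla h(I)$. In this section $H=h+f+f'$, where
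\begin{equation}\label{graded}
f=\sum_{j\geq0}f^{(j)},\quad \sum_{j\geq0}e^{js}|f^{(j)}|_s\leq\varepsilon,\qquad \int_{-\Theta}^\Theta|f'(\cdot,\cdot,t)|_{s_0}\,dt\leq\varepsilon,
\end{equation}
and each $f^{(j)}$ is a perturbation with spectrum in $\Sigma_j$. There is no condition on the spectrum of the perturbation $f'$, which will vanish except in the proof of Theorem~\ref{thm2}.

\subsection{Normal form}

\begin{lemma}\label{normal}
Let $0<\beta\leq1$ and $r=\beta/K^2$, and assume \eqref{graded} with $\varepsilon\leq\beta^2/(K^5s)$. Let $I_*$ be a real point within $r_0/2$ of $D$, and let $V\subset\R^n$ be a subspace such that
\[ \dist(k\cdot\omega(I_*),\Sigma_K)\geq\beta,\quad k\in\Z^n\setminus V,\quad |k|\leq K. \]
If $\|I(t)-I_*\|\leq r/4$ along a solution for $t\in[t_1,t_2]\subset[-\Theta,\Theta]$, then
\[ \|\pi_{V^\perp}(I(t_2)-I(t_1))\|\leq Cr/K. \]
\end{lemma}

\begin{proof}
We work with series $w=\sum_{k,j}w_{k,j}(I,t)e^{ik\cdot\theta}$ in which $w_{k,j}$ has spectrum in $\Sigma_j$. We keep track of the index $j$, and put
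\[ \|w\|_{r',s'}=\sum_{k,j}\sup\{|w_{k,j}(I,t)|\;|\;I\in\C^n,\ \|I-I_*\|<r',\ t\in\R\}\,e^{(|k|+j)s'}. \]
Both indices are added in products. This is consistent with the definition of a filtration, and the norm is submultiplicative. Cauchy's estimates then give the usual bound for $\mathrm{ad}_\chi=\{\cdot,\chi\}$:
\begin{equation}\label{lie}
\frac1{p!}\|\mathrm{ad}^p_\chi w\|_{r'-\varrho,s'-\varsigma}\leq\Big(\frac{C\|\chi\|_{r',s'}}{\varrho\varsigma}\Big)^p\|w\|_{r',s'}.
\end{equation}
Indeed, one uses half of each loss to estimate $\nabla\chi$, divides the other half into $p$ equal parts, and applies $p^p\leq e^pp!$.

Consider the homological equation
\begin{equation}\label{homo}
(\partial_t+ik\cdot\omega(I))\chi_{k,j}=w_{k,j},\quad k\notin V,\quad |k|+j\leq K.
\end{equation}
Fix a smooth odd real function $\psi$ with $\psi(x)=1/x$ for $|x|\geq1/2$. It belongs to $H^1(\R)$, so it is the Fourier transform of an integrable function. The operator $(i\beta)^{-1}\psi((D_t+k\cdot\omega(I_*))/\beta)$ therefore has norm at most $C/\beta$ on bounded functions. It does not enlarge spectra, and it inverts $\partial_t+ik\cdot\omega(I_*)$ on functions with spectrum in $\Sigma_K$. For $\|I-I_*\|<r$ we have $|k\cdot(\omega(I)-\omega(I_*))|\leq M\beta/K$. So a Neumann series solves \eqref{homo}, with
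\[ \sup|\chi_{k,j}|\leq C\beta^{-1}\sup|w_{k,j}|. \]
The solution has spectrum in $\Sigma_j$, is holomorphic in $I$ and is $C^1$ in $t$. The construction preserves reality.

Let $N=\lfloor Ks/4\rfloor$, $\varrho=r/(2N)$, $\varsigma=2/K$ and $\|\cdot\|_i=\|\cdot\|_{r-i\varrho,s-i\varsigma}$. We transform $h+f$ successively into $h+Z_i+F_i$, $0\leq i\leq N$, where $Z_i$ contains only harmonics $k\in V$, and
\[ \|F_i\|_i\leq e^{-i}\varepsilon,\qquad \|Z_i\|_i\leq\sum_{l<i}e^{-l}\varepsilon. \]
We start with $Z_0=0$ and $F_0=f$. Split $F_i=F^V+F^{\leq}+F^>$, where $F^V$ collects the terms with $k\in V$, and the other terms are sorted according to whether $|k|+j\leq K$. Let $\chi_i$ solve \eqref{homo} with $w=F^\leq$. Since $\varrho\varsigma\geq4\beta/(K^4s)$, we have
\begin{equation}\label{chi}
\|\chi_i\|_i\leq Ce^{-i}\varrho\varsigma/K.
\end{equation}
The time-one map of $\chi_i$, with $t$ frozen, is a time-dependent canonical transformation. It leads to $Z_{i+1}=Z_i+F^V$ and
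\[ F_{i+1}=F^>+\sum_{p\geq1}\frac{\mathrm{ad}^p_{\chi_i}(Z_i+F_i)}{p!}-\sum_{p\geq1}\frac{\mathrm{ad}^p_{\chi_i}F^\leq}{(p+1)!}. \]
As $\|F^>\|_{i+1}\leq e^{-2}\|F_i\|_i$, the bounds \eqref{lie} and \eqref{chi} give
\[ \|F_{i+1}\|_{i+1}\leq(e^{-2}+C/K)e^{-i}\varepsilon\leq e^{-i-1}\varepsilon, \]
which completes the induction.

Let $\tilde I(\theta,I,t)$ be the action variable after $N$ steps. By \eqref{chi}, the inverse flows together move the actions by at most $C\varrho/K$ and the angles by at most $C\varsigma/K$. Hence $\tilde I$ is holomorphic for $\|I-I_*\|<r/3$, $\max_l|\mathrm{Im}\,\theta_l|<s/3$, and $\|\tilde I-I\|\leq Cr/K$ there. In particular, its derivatives with respect to $(\theta,I)$ are bounded by $C$ along our solution. Since $\partial_\theta Z_N$ takes its values in $V$, we obtain
\[ \Big\|\frac d{dt}\pi_{V^\perp}\tilde I\Big\|\leq C\varepsilon e^{-Ks/4}+C|f'(\cdot,\cdot,t)|_{s_0}. \]
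The integral of the right-hand side over $[t_1,t_2]$ is at most $C\varepsilon\leq Cr/K$.
\end{proof}

\subsection{Stability estimates}

\begin{proposition}\label{stab}
Let $\beta_1,\dots,\beta_{n+1}$ be separating at order $K\geq K_0$, and assume \eqref{graded} with $\varepsilon\leq\beta_1^2/(K^5s)$. Then every solution satisfies
\[ \|I(t)-I(0)\|\leq\beta_{n+1},\quad |t|\leq e^{Ks/4}. \]
\end{proposition}

\begin{proof}
Let $J\subset[-\Theta,\Theta]$ be a compact interval containing $0$ on which $\|I(t)-I(0)\|\leq\beta_{n+1}/K^2$. By continuity, it suffices to improve this bound by a factor $2$.

Write $\omega(t)=\omega(I(t))$. We call a time $t$ \emph{$d$-resonant} if there are $d$ independent vectors $k\in\Z^n$ with $|k|\leq K$ and $\dist(k\cdot\omega(t),\Sigma_K)\leq\beta_d$. Every time is $0$-resonant and none is $(n+1)$-resonant. Let $d$ be the largest integer such that all times of $J$ are $d$-resonant, and choose $t_*\in J$ which is not $(d+1)$-resonant. Put $I_*=I(t_*)$, $\beta=\beta_{d+1}$ and $r=\beta/K^2$. The span $V$ of the vectors $k$ with $|k|\leq K$ and $\dist(k\cdot\omega(t_*),\Sigma_K)\leq\beta$ has dimension at most $d$.

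We claim that $\|I(t)-I_*\|<r/4$ on $J$, which gives the required improvement. If not, let $t_1\in J$ be a time nearest to $t_*$ at which $\|I(t_1)-I_*\|=r/4$. Write $\Delta I$ and $\Delta\omega$ for the increments between $t_*$ and $t_1$. By convexity and Lemma~\ref{normal},
\[ m\|\Delta I\|^2\leq\Delta\omega\cdot\Delta I\leq\|\pi_V\Delta\omega\|\|\Delta I\|+M\|\Delta I\|\,Cr/K. \]
Hence $\|\pi_V\Delta\omega\|\geq mr/8$. So $d\geq1$, and between $t_*$ and $t_1$ some coordinate of $\pi_V\omega(t)$ runs through an interval of length $r/K=K^{-3}\beta_{d+1}$.

On the other hand, each time $t$ between $t_*$ and $t_1$ is $d$-resonant. The $d$ corresponding vectors satisfy
\[ \dist(k\cdot\omega(t_*),\Sigma_K)\leq\beta_d+KMr\leq\beta, \]
so they belong to $V$, and therefore they span it. By Lemma~\ref{proj}, all coordinates of $\pi_V\omega(t)$ stay within $K^n\beta_d$ of $\Gamma_K$. This contradicts the separation property.
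\end{proof}

\section{Construction of drifting solutions}\label{s4}

\subsection{The model}\label{s41}

The open set $\nabla h(D)$ contains a rational vector. As $n\geq2$, there are $I^0\in D$ and a primitive $k\in\Z^n$ with $k\cdot\nabla h(I^0)=0$. After a symplectic change of variables given by a fixed matrix in $GL(n,\Z)$, we may assume that $\partial_{I_1}h(I^0)=0$. Write $q=(x,y)=(\theta_1,\theta_2)$. We consider the perturbations
\begin{equation}\label{model}
f=\dot U(t)I_2-\lambda^2(1-\cos x)\Big(1+\mu\,\re\big[p_\bb(x)e^{iy}v(t)\big]\Big),\quad p_\bb(x)=\frac{b_0+b_1e^{ix}+b_2e^{2ix}}2.
\end{equation}
Here $0<\lambda,\mu<1$, the function $U$ is real and $C^1$, the function $v$ is continuous with $|v|\leq1$, and $\bb=(b_0,b_1,b_2)$ lies in the unit ball of $\C^3$. In the original variables, $f$ is a trigonometric polynomial in $\theta$ whose degree is at most a constant $p_0$, and $|f|_{s_0}\leq C(\lambda^2+\sup|\dot U|)$.

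Taking $y-U(t)$ as a new angle, still called $y$, leaves the actions unchanged and turns $H$ into
\begin{equation}\label{model2}
h(I)-\lambda^2(1-\cos x)-\mu\lambda^2P(q,t),\quad P=(1-\cos x)\,\re\big[p_\bb(x)e^{iy}g(t)\big],\quad g:=ve^{iU}.
\end{equation}
Note that $|P|\leq1-\cos x$ and $\|\partial_qP\|\leq C$.

The actions $I_3,\dots,I_n$ are constant. We fix them at their values at $I^0$ and regard $h$ as a function of two variables. By cutting off the remainder of its second order Taylor expansion, we replace $h$ by a smooth function on $\R^2$ which satisfies $c\leq\nabla^2h\leq C$ and agrees with $h$ on a small disc centered at $I^0$ and contained in $D$. Define $I^\omega$ by $\nabla h(I^\omega)=(0,\omega)$, and fix a non-trivial compact interval $\Omega$ such that $I^\omega$ lies in the concentric disc of half the radius for $\omega\in\Omega$.

We shall find solutions whose action travels between the $O(\lambda)$-neighborhoods of the two endpoints of the curve $\{I^\omega\;|\;\omega\in\Omega\}$. We fix $\rho_0>0$ so small that such a solution has moved by more than $\rho_0$, in the original variables, before it can leave the disc. The modification of $h$ is then harmless. We also fix an integer $R\geq1+\max_\Omega|\omega|$.

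Let $\phi:\R\to[0,1]$ be a smooth even function, supported in $[-2,2]$ and equal to $1$ near $[-1,1]$. With a small constant $c_*$ to be chosen below, we put
\begin{equation}\label{grid}
\delta=c_*\lambda,\qquad \mathcal G=\delta\Z\cap[-R,R],\qquad g_\nu=\phi\Big(\frac{D_t-\nu}\delta\Big)g\quad(\nu\in\mathcal G).
\end{equation}
The main result of this section is that drift occurs as soon as $g$ has some content in each of these frequency bands.

\begin{proposition}\label{drift}
There are constants $c_*,C_*>0$ such that the following holds for small $\lambda$, uniformly in $0<\eta\leq1$. Let $U$ and $v$ be random, and assume that
\begin{equation}\label{rich}
\PP(|g_\nu(t)|<\eta)\leq\delta^2,\quad \nu\in\mathcal G,\quad t\in\R.
\end{equation}
Let $\mu=(\lambda\eta)^{C_*}$. Then there is a non-random $\bb$ such that, with probability at least $1-C\lambda$, the Hamiltonian $h+f$ given by \eqref{model} drifts in time $\mu^{-6}$.
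\end{proposition}

The proof occupies the next three subsections.

\subsection{The Melnikov potential}

For $\omega\in\Omega$, define $p_\omega(x)\geq0$ and a vector field $X_\omega$ by
\[ h(I^\omega+p_\omega(x)e_1)-h(I^\omega)=\lambda^2(1-\cos x),\qquad X_\omega(x)=\nabla h(I^\omega+p_\omega(x)e_1), \]
where $e_1=(1,0)$. Let $\zeta=2\lambda|\sin(x/2)|$, so that $\lambda^2(1-\cos x)=\zeta^2/2$. By the Morse lemma, $p_\omega$ is a smooth function of $(\omega,\zeta)$ which vanishes at $\zeta=0$, and
\[ X_\omega(x)=(0,\omega)+\zeta\,Y(\omega,\zeta), \]
with $Y=(Y_1,Y_2)$ smooth and $Y_1\geq c$. In particular, $p_\omega\leq C\lambda$ and $X_\omega$ is $C\lambda$-Lipschitz.

The solution $q_\omega$ of $\dot q=X_\omega(x)$ with $q_\omega(0)=(\pi,0)$ is a separatrix of the system with $\mu=0$. It has the form $q_\omega(t)=(\bar x(\lambda t),\omega t+\bar y(\lambda t))$, where $\bar x=4\arctan e^\varphi$ and
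\[ \varphi'=Y_1\Big(\omega,\frac{2\lambda}{\cosh\varphi}\Big),\qquad \bar y'=\frac2{\cosh\varphi}\,Y_2\Big(\omega,\frac{2\lambda}{\cosh\varphi}\Big),\qquad \varphi(0)=\bar y(0)=0. \]
These equations also make sense for $\lambda=0$. Solving the first by quadrature, we get $c\leq\varphi'\leq C$ and $|\partial_\omega\varphi(t)|\leq C|t|$. Hence $\bar x$ tends exponentially fast to $0$ and $2\pi$ at $-\infty$ and $+\infty$, and $\bar y$, $\partial_\omega\bar y$ are bounded. The function $W=(1-\cos\bar x)p_\bb(\bar x)e^{i\bar y}$ thus satisfies
\begin{equation}\label{W}
|W(t)|+|W'(t)|+|\partial_\omega W(t)|\leq Ce^{-c|t|}.
\end{equation}

For $\xi=(\tau,y)\in\R^2$, let
\[ \mathcal M^\pm_\omega(\xi)=\lambda\int_{\pm t>0}P(q_\omega(t)+(0,y),\tau+t)\,dt. \]
The Melnikov potential $\mathcal M_\omega=\mathcal M_\omega^++\mathcal M_\omega^-$ is then
\[ \mathcal M_\omega(\tau,y)=\re\big[e^{iy}A_\omega(\tau)\big],\qquad A_\omega(\tau)=\lambda\int_\R W(\lambda t)e^{i\omega t}g(\tau+t)\,dt. \]
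From \eqref{W}, with the derivative in $\tau$ placed on the kernel, we obtain
\begin{equation}\label{Abounds}
|A_\omega|+|\partial_\tau A_\omega|+|\mathcal M^\pm_\omega|\leq C,\qquad |\partial_\omega A_\omega|+|\partial_\omega\mathcal M_\omega^\pm|\leq C/\lambda.
\end{equation}

We need $|A_\omega|$ to be far from constant for all $\omega$ simultaneously. Put
\[ \Lambda=\lambda^{-2}\eta^{-1},\qquad \rho=\lambda^2\eta^6. \]
An interval $J=[t-\Lambda,t+\Lambda]$ is called a \emph{window}. It is \emph{good} if $\max_J|A_\omega|-\min_J|A_\omega|\geq\rho$ for every $\omega\in\Omega$.

\begin{lemma}\label{good}
Let $c_*$ be small enough. Assume \eqref{rich}, and let $\bb$ be uniformly distributed in the unit ball, independently of $(U,v)$. Then each window is good with probability at least $1-C\lambda$.
\end{lemma}

\begin{proof}
Let $t$ be the center of the window $J$. With probability at least $1-C\lambda$, we have $|g_\nu(t)|\geq\eta$ for all $\nu\in\mathcal G$. We fix such a $g$ and first show that
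\begin{equation}\label{lower}
\max_J|A_\omega|\geq c\eta\quad\text{whenever }\omega\in\Omega\text{ and }\|\bb\|=1.
\end{equation}
We have $A_\omega=F((D_t+\omega)/\lambda)g$, where $F(\sigma)=\int W(t)e^{i\sigma t}dt$ is uniformly bounded in $C^2$. The function $W$ is never identically zero, and it depends continuously in $L^1$ on $(\omega,\lambda,\bb)$, including at $\lambda=0$. By compactness, we can choose $c_*$ so that $|F|\geq c_*$ on some interval $[\sigma_0-3c_*,\sigma_0+3c_*]$ with $|\sigma_0|\leq C$. Take $\nu\in\mathcal G$ with $|\nu+\omega-\lambda\sigma_0|\leq\delta$. Then
\[ g_\nu=\psi(D_t)A_\omega,\qquad \psi(\sigma)=\frac{\phi((\sigma-\nu)/\delta)}{F((\sigma+\omega)/\lambda)}. \]
Two integrations by parts show that the kernel of $\psi(D_t)$ at the point $\tau$ is at most $C\lambda(1+\lambda|\tau|)^{-2}$ in modulus. Hence $\eta\leq C\max_J|A_\omega|+C/(\lambda\Lambda)$. As $1/(\lambda\Lambda)=\lambda\eta$, this proves \eqref{lower}.

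Fix $\omega$. For each $\tau$, $A_\omega(\tau)$ is a linear form in $\bb$. We choose $\tau_1,\tau_2,\tau_3\in J$ successively, each time applying \eqref{lower} to a unit vector annihilated by the forms already chosen. Each of the three forms is then at distance at least $c\eta$ from the span of the preceding ones. So the map $\bb\mapsto(A_\omega(\tau_i))_{1\leq i\leq3}$ has real Jacobian at least $c\eta^6$. The set of points in a bounded part of $\C^3$ whose three moduli differ by at most $2\rho$ has volume at most $C\rho^2$. Therefore the oscillation of $|A_\omega|$ on $J$ is at least $2\rho$, except with probability at most $C\rho^2\eta^{-6}$.

We apply this to $C/(\lambda\rho)$ equally spaced values of $\omega$, and use \eqref{Abounds} for the values in between. The total exceptional probability is at most $C\rho\lambda^{-1}\eta^{-6}=C\lambda$.
\end{proof}

\subsection{The action of one turn}

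Let $\ell$ be the Legendre transform of $h$. The Lagrangian of \eqref{model2} is
\[ \mathcal L=\ell(\dot q)+\lambda^2(1-\cos x)+\mu\lambda^2P(q,t). \]
Since $c\leq\nabla^2\ell\leq C$, minimizers with fixed endpoints exist and solve the equations of motion, and the minimal action is continuous in the endpoints. Let
\[ E_\omega=\ell(\dot q)-(I^\omega+p_\omega(x)e_1)\cdot\dot q+h(I^\omega+p_\omega(x)e_1). \]
By uniform convexity, $c\|\dot q-X_\omega(x)\|^2\leq E_\omega\leq C\|\dot q-X_\omega(x)\|^2$. The definition of $p_\omega$ gives
\begin{equation}\label{calib}
\mathcal L=I^\omega\cdot\dot q+p_\omega(x)\dot x-h(I^\omega)+E_\omega+\mu\lambda^2P.
\end{equation}
Since $\ell(\dot q)-I^\omega\cdot\dot q+h(I^\omega)\geq0$, it also gives
\begin{equation}\label{control}
\lambda^2|P|\leq\lambda^2(1-\cos x)\leq E_\omega+p_\omega(x)\dot x.
\end{equation}

For $\xi=(\tau,y)$ and $\xi'=(\tau',y')$, let $\mathcal A(\xi,\xi')$ be the minimal action of curves in $\R^2$ with $q(\tau)=(\pi,y)$ and $q(\tau')=(3\pi,y')$.

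\begin{lemma}\label{turn}
There is a constant $0<\gamma_0\leq1/5$ with the following property. Assume that $\lambda$ is small, $\mu\leq\lambda^8$, $\omega\in\Omega$ and
\begin{equation}\label{far}
\tau'-\tau\geq\mu^{-3},\qquad |y'-y-\omega(\tau'-\tau)|\leq\mu^{-1/2}.
\end{equation}
Then, with $\mathcal A_\omega^0=2\pi I_1^\omega+\int_0^{2\pi}p_\omega$,
\[ \mathcal A(\xi,\xi')=\mathcal A^0_\omega+I_2^\omega(y'-y)-h(I^\omega)(\tau'-\tau)+\mu\lambda\big(\mathcal M_\omega^+(\xi)+\mathcal M_\omega^-(\xi')\big)+O(\mu^{1+\gamma_0}). \]
Moreover, at both ends of any minimizer we have $\dot x>0$ and $I=I^\omega+O(\lambda)$.
\end{lemma}

\begin{proof}
By \eqref{calib}, we have to estimate the minimum of $\mathcal R(q)=\int_\tau^{\tau'}(E_\omega+\mu\lambda^2P)\,dt$. Let
\[ q^+(t)=q_\omega(t-\tau)+(0,y),\qquad q^-(t)=q_\omega(t-\tau')+(2\pi,y'). \]
The function $E_\omega$ vanishes along these two curves.

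For the upper bound, let $T_1=(\tau'-\tau)/3$. Follow $q^+$ during the first third of the interval and $q^-$ during the last third, and interpolate affinely in between. In the middle third, $|x-2\pi|\leq Ce^{-c\lambda T_1}$ and $\|\dot q-(0,\omega)\|\leq C\mu^{-1/2}/T_1$. So this part contributes at most $C/(\mu T_1)+CT_1e^{-c\lambda T_1}\leq C\mu^2$. The omitted tails of $\mathcal M^\pm_\omega$ are $O(e^{-c\lambda T_1})$. Thus
\[ \min\mathcal R\leq\mu\lambda\big(\mathcal M_\omega^+(\xi)+\mathcal M_\omega^-(\xi')\big)+C\mu^2. \]

Now let $q$ be a minimizer. By \eqref{control}, $(1-\mu)\int E_\omega\leq\mathcal R(q)+C\mu\lambda\leq C\mu$. Hence $\dot q-X_\omega(x)$ has $L^2$ norm at most $C\mu^{1/2}$. Let $C_0\lambda$ be a Lipschitz constant for $X_\omega$, and let $T_2=|\log\mu|/(8C_0\lambda)$. Gronwall's lemma gives
\begin{equation}\label{gron}
\|q-q^+\|\leq C\mu^{1/2}T_2^{1/2}\mu^{-1/8}\leq\mu^{1/4}\quad\text{on }[\tau,\tau+T_2].
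\end{equation}
The same bound holds for $q-q^-$ on $[\tau'-T_2,\tau']$. Consequently, for a suitable $\gamma_0$, the integrals of $\lambda^2P$ over these two intervals are $\lambda\mathcal M^+_\omega(\xi)+O(\mu^{\gamma_0})$ and $\lambda\mathcal M_\omega^-(\xi')+O(\mu^{\gamma_0})$. Moreover, $x=2\pi+O(\mu^{\gamma_0})$ at the times $\tau+T_2$ and $\tau'-T_2$. Integrating \eqref{control} between these two times bounds the remaining part of $\int\lambda^2|P|$ by $C\mu+C\mu^{\gamma_0}$. As $E_\omega\geq0$, the lower bound follows.

Finally, the equations of motion give $\|\ddot q\|+\|\ddot q^+\|\leq C\lambda^2$. Using \eqref{gron} at time $\tau+1$, we get $\dot q(\tau)=X_\omega(\pi)+O(\lambda^2)$, and similarly at $\tau'$. Since $X_\omega(\pi)=(0,\omega)+O(\lambda)$ has first component at least $c\lambda$, the last assertion follows.
\end{proof}

\subsection{Proof of Proposition~\ref{drift}}

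Take $C_*=\max\{60,6/\gamma_0\}$, and let $\bb$ be random as in Lemma~\ref{good}. By Fubini's theorem, it suffices to prove the probability estimate for the joint law. Let $\omega_0<\dots<\omega_N$ be a subdivision of $\Omega$ with steps at most $\mu^2$, where $N\leq C\mu^{-2}$.

\medskip
\emph{Step 1: choice of times.} Let $N_1=\lceil1/(\lambda\rho)\rceil$. For $1\leq j\leq2N$, consider a group of $N_1$ disjoint windows inside $[2j\mu^{-3},2j\mu^{-3}+3\Lambda N_1]$. By Lemma~\ref{good} and Markov's inequality, with probability at least $1-C\lambda$, at least three quarters of all these windows are good. We assume this from now on. Then we can select $N$ groups in each of which at least half of the windows are good. We number them from $1$ to $N$ in chronological order.

\medskip
\emph{Step 2: wells of the Melnikov potential.} Fix $1\leq i\leq N$ and write $A=A_{\omega_i}$. Let $J_1<\dots<J_p$ be the good windows of the $i$-th group, and let $a_l=\max_{J_l}|A|$. There is $1<l<p$ such that
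\[ a_l\geq\max\{a_{l-1},a_{l+1}\}-\rho/2. \]
Otherwise, starting from the middle index, we could reach $1$ or $p$ while increasing $a_l$ by $\rho/2$ at each step. This would give $\sup|A|\geq c/\lambda$, contrary to \eqref{Abounds}.

Let $\tau_*\in J_l$ satisfy $|A(\tau_*)|=a_l$. Since $J_{l-1}$ and $J_{l+1}$ are good, each contains a point where $|A|\leq a_l-\rho/2$. In particular $a_l\geq\rho/2$. Let $[\tau_-,\tau_+]$ be the closure of the component of $\{|A|>a_l-\rho/4\}$ containing $\tau_*$. It lies between these two points. On it we have $|A|\geq\rho/4$, so there is a $C/\rho$-Lipschitz determination of $\arg A$. Put
\[ \mathcal B_i=\{(\tau,y)\;|\;\tau_-\leq\tau\leq\tau_+,\ |y+\arg A(\tau)-\pi|\leq\pi/2\},\qquad \xi_i^*=(\tau_*,\pi-\arg A(\tau_*)). \]
Then $\mathcal M_{\omega_i}(\xi_i^*)=-a_l$, and
\begin{equation}\label{well}
\min_{\partial\mathcal B_i}\mathcal M_{\omega_i}\geq\mathcal M_{\omega_i}(\xi_i^*)+\rho/4,\qquad \mathrm{diam}\,\mathcal B_i\leq C\Lambda N_1/\rho\leq\mu^{-1/4}.
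\end{equation}

\medskip
\emph{Step 3: minimization.} Let $\xi_0=(0,0)$. The properties \eqref{well} are preserved when $\mathcal B_i$ is translated in $y$ by a multiple of $2\pi$. We choose these translations successively, and then a point $\xi_{N+1}$ with time coordinate $(4N+2)\mu^{-3}\leq\mu^{-6}$, so that the following holds: for all choices of $\xi_i=(\tau_i,y_i)\in\mathcal B_i$, $1\leq i\leq N$, each pair $(\xi_i,\xi_{i+1})$, $0\leq i\leq N$, satisfies \eqref{far} with $\omega=\omega_i$. Now minimize
\[ \sum_{i=0}^N\mathcal A(\xi_i,\xi_{i+1})\quad\text{over }\mathcal B_1\times\cdots\times\mathcal B_N. \]
Consider this sum as a function of $\xi_i$ alone. In Lemma~\ref{turn}, the terms linear in $\xi_i$ from the two adjacent turns combine into a linear function with slope $O(\mu^2)$, which varies by $O(\mu^{7/4})$ on $\mathcal B_i$. By \eqref{Abounds}, replacing $\mathcal M^-_{\omega_{i-1}}$ by $\mathcal M^-_{\omega_i}$ changes the sum by $O(\mu^3)$. So the sum equals
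\[ \text{constant}+\mu\lambda\mathcal M_{\omega_i}(\xi_i)+O(\mu^{1+\gamma_0}). \]
Since $\mu^{\gamma_0}\leq\lambda^4\rho$, it follows from \eqref{well} that at a minimum every $\xi_i$ is interior to $\mathcal B_i$.

Concatenate the corresponding minimizers, the $i$-th being translated by $2\pi i$ in $x$. By Lemma~\ref{turn}, $\dot x>0$ on both sides of the junction at time $\tau_i$. So any small variation of the curve near $\tau_i$ still crosses $\{x=(2i+1)\pi\}$ at a point of $\mathcal B_i$, and it cannot have smaller action. The concatenated curve therefore solves the equations of motion across the junctions. Its action variable starts at $I^{\omega_0}+O(\lambda)$ at time $0$, and reaches $I^{\omega_N}+O(\lambda)$ by time $\mu^{-6}$. \qed

\subsection{Phase modulation}

We now take $v=1$, and show how to obtain \eqref{rich} from products of order $L$ of the signals which make up $U$. We use the following inequality of Brudnyi and Ganzburg \cite{BG73}. If $\mathcal K\subset\R^N$ is a convex body, $\mathcal E\subset\mathcal K$ has positive measure, and $G$ is a real polynomial of degree at most $d$, then
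\begin{equation}\label{remez}
\sup_{\mathcal K}|G|\leq\Big(\frac{4N\,\mathrm{vol}\,\mathcal K}{\mathrm{vol}\,\mathcal E}\Big)^d\sup_{\mathcal E}|G|.
\end{equation}
It extends to complex-valued $G$ by considering $\re(e^{i\varphi}G)$.

\begin{lemma}\label{modul}
Let $\lambda$ be small, $L\geq1$ an integer and $0<\eta_0\leq1$. For each $\nu\in\mathcal G$, let $w_{\nu,1},\dots,w_{\nu,L}$ be random smooth functions, bounded by $1$, such that
\[ \spec(w_{\nu,1}\cdots w_{\nu,L})\subset[\nu-\delta,\nu+\delta],\qquad \PP(|w_{\nu,l}(t)|<\eta_0)\leq\frac{\delta^2}{2L}\quad(t\in\R). \]
Let the $z_{\nu,l}$ be uniform in the unit disc, independent of each other and of these functions. Put
\[ U=\vartheta\sum_{\nu,l}\re(z_{\nu,l}w_{\nu,l}),\qquad \vartheta=\eta_0(\delta/L)^{10}. \]
Then $g=e^{iU}$ satisfies \eqref{rich} with $\eta=\vartheta^{2L}$.
\end{lemma}

\begin{proof}
Fix $\nu$ and $t$, and condition on the functions $w$. Outside an event of probability at most $\delta^2/2$, we have $|w_{\nu,l}(t)|\geq\eta_0$ for all $l$. There are $N\leq CL/\delta$ complex variables $z$. Replacing $e^{iU}$ by $\sum_{j\leq3L}(iU)^j/j!$ in the definition of $g_\nu(t)$ gives a polynomial $G$ of degree at most $3L$ on $\C^N=\R^{2N}$. On the unit polydisc,
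\[ |g_\nu(t)-G|\leq C(N\vartheta)^{3L}\leq\vartheta^{2L}. \]
The filter in \eqref{grid} fixes the product of the $w_{\nu,l}$, so
\[ \partial_{z_{\nu,1}}\cdots\partial_{z_{\nu,L}}G(0)=(i\vartheta/2)^L\,w_{\nu,1}(t)\cdots w_{\nu,L}(t). \]
Bernstein's inequality $|p'(0)|\leq\deg p\cdot\sup_{[-1,1]}|p|$, applied to each variable in turn, shows that $\sup|G|\geq(\vartheta\eta_0/(6L))^L$ on the polydisc. Then \eqref{remez} gives
\[ \PP(|G|\leq2\vartheta^{2L})\leq8N(12L\vartheta/\eta_0)^{1/3}\leq C\delta^{7/3}\leq\delta^2/2.\qedhere \]
\end{proof}

In all applications we take $\varepsilon=C_1\lambda^2$, where $C_1$ is a constant large enough for \eqref{model} to have size at most $\varepsilon$. Thus $\delta$ is a fixed multiple of $\sqrt\varepsilon$.

\begin{proposition}\label{driftset}
Let $\varepsilon$ be small, depending on $\Sigma$, and assume that $L\Sigma$ is $\delta$-dense in $[-R,R]$. Then there is a perturbation with spectrum in $\Sigma$, of degree at most $p_0$ in $\theta$, such that $|f|_{s_0}\leq\varepsilon$ and $h+f$ drifts in time $(L/\varepsilon)^{CL}$.
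\end{proposition}

\begin{proof}
For $\nu\in\mathcal G$, choose $\sigma_{\nu,1},\dots,\sigma_{\nu,L}\in\Sigma$ whose sum is within $\delta$ of $\nu$. Apply Lemma~\ref{modul} with $w_{\nu,l}=e^{i\sigma_{\nu,l}t}$ and $\eta_0=1$. Then $\dot U$ has spectrum in $\Sigma$ and $|\dot U|\leq\lambda^2$. Proposition~\ref{drift} applies with $\eta=(\delta/L)^{20L}$, and we pick a value of $z$ for which drift occurs.
\end{proof}

\section{Proof of the main results}\label{s5}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For the lower bound, assume \eqref{dir} with $\kappa\leq1$. Put
\[ Q=\varepsilon^{-1/5},\qquad K=\lfloor Q^{\kappa/(n+4)^2}\rfloor,\qquad \eta=K^{-(n+4)^2}\geq Q^{-\kappa}, \]
and take $T\in[1,Q]$ with $\Sigma\subset B(T,\eta)$. For the filtration $\Sigma_j=B(T,j\eta)$, the perturbation $f=f^{(1)}$ satisfies \eqref{graded} with $s=s_0$ and with $e^{s_0}\varepsilon$ in place of $\varepsilon$. Lemma~\ref{scales}(a) gives separating numbers with $\beta_1\geq Q^{-2}$. As $K^5\leq Q^{5/36}$, the smallness condition of Proposition~\ref{stab} holds for small $\varepsilon$. Hence
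\[ \|I(t)-I(0)\|\leq1/K,\quad |t|\leq e^{Ks_0/4}, \]
and so $a(\Sigma)\geq\kappa/(5(n+4)^2)$.

For the upper bound, assume that \eqref{nek} holds with an exponent $a>0$, and let $0<\kappa<\kappa'<2a$. Apply Lemma~\ref{alternative} to $S=\Sigma$. In case (1), Proposition~\ref{driftset} gives a perturbation which drifts in time $\exp(C\varepsilon^{-\kappa'/2}|\log\varepsilon|)$. This contradicts \eqref{nek} if $\varepsilon$ is small. So case (2) occurs for all small $\delta$. Taking $Q=C/\delta$, we obtain $\kappa(\Sigma)\geq\kappa$, and we let $\kappa$ tend to $2a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
(i) We may assume $\kappa\leq1$. Let $Q=\varepsilon^{-1/5}$, let $T$ be given by \eqref{dirS}, and put
\[ K=\lfloor Q^{\kappa/(2(n+4)^2)}\rfloor,\qquad \eta=K^{-(n+4)^2}\geq Q^{-\kappa/2},\qquad \eta'=Q^{-\kappa}. \]
Let $\psi$ be the even $2\pi$-periodic function which equals $1$ on $[0,\eta']$, vanishes on $[\eta,\pi]$, and is affine in between. Writing it as a difference of two triangle functions, we see that its Fourier coefficients have $\ell^1$ norm at most $(\eta+\eta')/(\eta-\eta')\leq e^{s_0/2}$. So the real function $\bar u=\psi(TD_t)u$ satisfies
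\[ |\bar u|\leq e^{s_0/2},\qquad \spec(\bar u)\subset B(T,\eta),\qquad \EE|u(t)-\bar u(t)|^2=\int|1-\psi(T\sigma)|^2d\mathcal S\leq e^{-Q^\kappa}. \]

Let $\bar f$ be obtained by substituting $\bar u$ for $u$ in \eqref{driven}, and let $f'=f-\bar f$. Grouping the terms of $\bar f$ by degree, we see that it satisfies the first part of \eqref{graded} for $\Sigma_j=B(T,j\eta)$ and $s=s_0/2$. Moreover,
\[ \EE|f'(\cdot,\cdot,t)|_{s_0}\leq\sum_ij_ie^{j_is_0/2}|f^i|_{s_0}e^{-Q^\kappa/2}\leq C\varepsilon e^{-Q^\kappa/2}. \]
By Markov's inequality, the second part of \eqref{graded} fails with probability at most
\[ C\exp(Ks_0/8-Q^\kappa/2)\leq\exp(-Q^\kappa/4). \]
Outside this event, Proposition~\ref{stab} applies as in the previous proof.

\medskip
(ii) We may assume $a<1$. For small $\delta$, let $L=\lfloor\delta^{-a/2}\rfloor$ and
\[ S=\{0\}\cup\big\{\sigma\in\delta^2\Z\;\big|\;|\sigma|\leq1/\delta,\ \ \mathcal S([\sigma-\delta^2,\sigma+\delta^2])\geq e^{-L}\big\}. \]
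Cauchy's estimates give $\int\sigma^{2j}d\mathcal S\leq(j!/s_1^j)^2$ for all $j$, so $\mathcal S$ has exponential tails. Thus the mass of $\mathcal S$ outside $S+[-\delta^2,\delta^2]$ is at most $C\delta^{-3}e^{-L}+Ce^{-c/\delta}$. Apply Lemma~\ref{alternative} with the exponents $a/4<a/2$. In case (2), the set $S+[-\delta^2,\delta^2]$ is contained in $B(T,2C\delta^{a/4})$, with $1\leq T\leq C/\delta$. If this happened for all small $\delta$, then \eqref{dirS} would hold with $\kappa=a/5$. So case (1) occurs for arbitrarily small $\delta$. We fix such a $\delta$, together with the corresponding $\lambda$ and $\varepsilon$.

We first use $N'=\lceil e^{3L}\rceil$ independent copies $u_1,\dots,u_{N'}$ of $u$. Let $\zeta_1,\dots,\zeta_{N'}$ be further independent variables, uniform in the unit disc, and let $C_\phi$ be the $L^1$ norm of the kernel of $\phi(D_t)$. Put $w_0=1$ and, for $\sigma\in S\setminus\{0\}$,
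\[ u_{i,\sigma}=\frac1{C_\phi}\phi\Big(\frac{D_t-\sigma}{\delta^2}\Big)u_i,\qquad w_\sigma=\frac1{N'}\sum_{i=1}^{N'}\zeta_iu_{i,\sigma}. \]
These functions are bounded by $1$ and have spectrum within $2\delta^2$ of $\sigma$. By the definition of $S$, we have $\EE|u_{i,\sigma}(t)|^2\geq ce^{-L}$, hence $\PP(|u_{i,\sigma}(t)|\geq e^{-L})\geq e^{-2L}$. So, except with probability at most $\exp(-e^L)$, there is an index $i$ with $|u_{i,\sigma}(t)|\geq e^{-L}$. Integrating over the corresponding $\zeta_i$, we find
\[ \PP(|w_\sigma(t)|<e^{-5L})\leq\exp(-e^L)+4e^{-2L}\leq\delta^2/(2L). \]
Each $\nu\in\mathcal G$ is within $\delta/2$ of a sum of $L$ elements of $S$, and $2L\delta^2\leq\delta/2$. So Lemma~\ref{modul} applies to the corresponding functions $w_\sigma$, with $\eta_0=e^{-5L}$, and it gives \eqref{rich} with $\eta\geq e^{-12L^2}$. By Proposition~\ref{drift}, with probability at least $1-C\lambda$ there is drift in time
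\[ \Theta=\exp(CL^2)\leq\exp(\varepsilon^{-a}). \]
By Fubini's theorem, this remains true for some fixed values of $z$ and $\zeta$. For these values,
\[ \dot U=\sum_{i=1}^{N'}\psi_i*u_i, \]
where the $\psi_i$ are non-random real Schwartz functions with $\sum_i\|\psi_i\|_{L^1}\leq C\vartheta L\delta^{-2}\leq\lambda^2$.

It remains to return to a single copy of $u$. With $v=1$, the Hamiltonian \eqref{model} depends only on $\dot U$, and the set of $\dot U\in C([0,\Theta])$ for which it drifts in time $\Theta$ is open. Replace $u_i$ by $u(\cdot-\tau_i)$, where the $\tau_i$ are independent and uniform in $[0,\Theta']$. By the ergodic theorem, for almost every $u$, the joint law of these $N'$ translates converges weakly to the law of $(u_1,\dots,u_{N'})$ as $\Theta'\to\infty$. By openness and Fatou's lemma, the probability of drift is at least $1-2C\lambda$ for large $\Theta'$. By Fubini's theorem, the same holds for some non-random delays $\tau_i$.

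Finally, we replace the convolutions by finite Riemann sums. These converge uniformly, because $u$ is bounded and uniformly Lipschitz. By openness again, sufficiently fine sums give a perturbation of the form \eqref{driven}, with all $j_i\leq1$ and of size $C_1\lambda^2=\varepsilon$, which drifts in time $\Theta$ with probability at least $1-3C\lambda$.
\end{proof}

\section{Stability beyond all orders}\label{s6}

When $\kappa(\Sigma)=0$, one may still ask for stability during times longer than any power of $1/\varepsilon$. For trigonometric polynomials the answer is purely algebraic.

\begin{theorem}\label{thm3}
Let $n\geq2$ and let $h$ satisfy \eqref{convex}.

(i) Assume that $\Sigma$ generates a proper subgroup of $\R$. Let $p,N\geq1$ be integers and let $0<\rho\leq1$. If $\varepsilon$ is small enough, then for any perturbation with spectrum in $\Sigma$, of degree at most $p$ in $\theta$ and with $|f|_{s_0}\leq\varepsilon$, all solutions satisfy
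\[ \|I(t)-I(0)\|\leq\rho,\quad |t|\leq\varepsilon^{-N}. \]
If $\Sigma$ has upper box dimension zero, the same conclusion holds without restriction on the degree.

(ii) Assume that $\Sigma$ generates $\R$. Then there is $N$ such that, for all small $\varepsilon$, some perturbation with spectrum in $\Sigma$, of degree at most $p_0$ and with $|f|_{s_0}\leq\varepsilon$, produces drift in time $\varepsilon^{-N}$.
\end{theorem}

For instance, (i) applies to every countable compact spectrum. Part (ii) applies to the symmetrized middle-third Cantor set, although this set has measure zero.

\begin{proof}
(i) Take $\Sigma_j=j\Sigma$ and fix $K\geq\max\{K_0,8(p+1)N\}$. The set $\Gamma_K$ is compact, and multiplication by $(K^{2n})!$ maps it into the group generated by $\Sigma$. A proper subgroup of $\R$ has empty interior. So Lemma~\ref{scales}(c) gives separating numbers, independent of $\varepsilon$, with $\beta_{n+1}=\rho$. For $s=|\log\varepsilon|/(2p+2)$ we have $e^s|f|_s\leq\sqrt\varepsilon$. Proposition~\ref{stab} applies for small $\varepsilon$, and $e^{Ks/4}\geq\varepsilon^{-N}$.

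If $\Sigma$ has upper box dimension zero, take instead
\[ s=s_0,\qquad j_0=\lfloor|\log\varepsilon|/(2s_0)\rfloor,\qquad \Sigma_j=\lfloor j/j_0\rfloor\Sigma,\qquad K=9Nj_0, \]
where the $0$-fold sumset is $\{0\}$. Then $f=f^{(j_0)}$ satisfies \eqref{graded} with $\sqrt\varepsilon$ in place of $\varepsilon$. The fixed sumset $\Sigma_K=9N\Sigma$ has upper box dimension zero, so it lies within $\beta=\varepsilon^{1/5}$ of a set with $\varepsilon^{-o(1)}$ points. We conclude by Lemma~\ref{scales}(b) and Proposition~\ref{stab}.

(ii) By Baire's theorem, some sumset $j\Sigma$ has an interior point. Hence $L\Sigma\supset[-R,R]$ for some $L$ independent of $\varepsilon$, and Proposition~\ref{driftset} applies.
\end{proof}

\section{Optimal stability time for almost periodic perturbations}\label{s7}

Let $\gamma>0$ and let $\alpha=(\alpha_i)_{i\geq1}$ be a sequence of real frequencies. For a finitely supported integer sequence $l$, put $|l|_\gamma=\sum_ii^\gamma|l_i|$. We consider the perturbations
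\begin{equation}\label{ap}
f=\sum_{k,l}f_{k,l}(I)e^{i(k\cdot\theta+l\cdot\alpha t)},\qquad \sum_{k,l}\sup|f_{k,l}|\,e^{(|k|+|l|_\gamma)s_0}\leq\varepsilon.
\end{equation}
These weights are customary in KAM theory with infinitely many frequencies, see for instance \cite{MP21}.

\begin{theorem}\label{thm4}
Let $n\geq2$, let $h$ satisfy \eqref{convex}, and let $0<b<1/2$. There are $c,C>0$, independent of $\alpha$, with the following properties.

(i) For small $\varepsilon$, every $\alpha$ and every $f$ as in \eqref{ap}, all solutions satisfy
\[ \|I(t)-I(0)\|\leq\varepsilon^b,\quad |t|\leq\exp\left(c|\log\varepsilon|^{1+\gamma}\right). \]

(ii) For almost every $\alpha\in[1,2]^\N$, with respect to the product of Lebesgue measures, and for all $\varepsilon\leq\varepsilon_0(\alpha)$, there is $f$ as in \eqref{ap} such that $h+f$ drifts in time $\exp\left(C|\log\varepsilon|^{1+\gamma}\right)$.
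\end{theorem}

\begin{proof}
We use the filtration $\Sigma_j=\{l\cdot\alpha\;|\;|l|_\gamma\leq j\}$. Then \eqref{ap} implies \eqref{graded} with $s=s_0$ and with $e^{s_0}\varepsilon$ in place of $\varepsilon$.

(i) For every $x>0$,
\[ \#\Sigma_K\leq e^{xK}\sum_le^{-x|l|_\gamma}=e^{xK}\prod_{i\geq1}\coth(xi^\gamma/2)\leq\exp(xK+Cx^{-1/\gamma}), \]
where the logarithm of the product was compared with an integral. The choice $x=K^{-\gamma/(1+\gamma)}$ gives $\#\Sigma_K\leq N:=\exp(CK^{1/(1+\gamma)})$. Fix $b<b'<1/2$ and take $K=\lfloor c|\log\varepsilon|^{1+\gamma}\rfloor$, with $c$ so small that $N^{6n^3}\leq\varepsilon^{b-b'}$. The result follows from Lemma~\ref{scales}(b), with $\beta=\varepsilon^{b'}$, and Proposition~\ref{stab}.

(ii) We need the fact that signed sums of $N$ random numbers are exponentially dense. This is close to a theorem of Lueker \cite{Lue98}, and we include a short proof. The function $F_N(t)=\prod_{i\leq N}\cos^2(\alpha_it/2)$ is the Fourier transform of a probability measure $\varpi_N$ carried by $\Sigma_K$, where $K=\lceil N^{1+\gamma}\rceil$. Let
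\[ q=\sup_{|t|\geq1/R}\int_1^2\cos^2(xt/2)\,dx<1,\qquad \delta_N=q^{N/2},\qquad \psi(x)=\max\{0,1-|x|/\delta_N\}. \]
We have $\hat\psi\geq0$, $\int\hat\psi=2\pi$, and $\hat\psi\geq\delta_N/2$ on $[-1,1]$. For $|x|\leq R$, write
\[ 2\pi(\psi*\varpi_N)(x)=\int F_N(t)\hat\psi(t)\cos(xt)\,dt. \]
The region $|t|\leq1/R$ contributes at least $c\delta_N/\sqrt N$. The rest is bounded, uniformly in $x$, by a random variable with mean at most $2\pi q^N$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $\psi*\varpi_N>0$ on $[-R,R]$ for all large $N$. Thus, for all small $\delta$, the set $\Sigma_K$ is $\delta$-dense in $[-R,R]$ for some $K\leq C|\log\delta|^{1+\gamma}$.

For $\nu\in\mathcal G$, choose $\sigma_\nu\in\Sigma_K$ within $\delta$ of $\nu$. In \eqref{model}, take $U=0$ and
\[ v(t)=\frac{e^{-Ks_0}}{\#\mathcal G}\sum_{\nu\in\mathcal G}z_\nu e^{i\sigma_\nu t}, \]
with the $z_\nu$ independent and uniform in the unit disc. This perturbation satisfies \eqref{ap} with $\varepsilon=C_1\lambda^2$. The quantity $g_\nu(t)$ is linear in $z$, and the coefficient of $z_\nu$ has modulus $e^{-Ks_0}/\#\mathcal G$. So \eqref{rich} holds with $\eta=\delta e^{-Ks_0}/\#\mathcal G$, and Proposition~\ref{drift} completes the proof.
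\end{proof}

\section{Concluding remarks}\label{s8}

Theorem~\ref{thm1} decides when $a(\Sigma)$ is positive. For $\kappa(\Sigma)\leq1$ it also determines $a(\Sigma)$ up to a factor depending only on $n$. We have not tried to optimize this factor, and for Diophantine quasi-periodic perturbations our lower bound is in general weaker than the exponent of \cite{Bou15}. In particular, it does not address the values conjectured by Chirikov and Lochak which are discussed there. We do not know whether $a(\Sigma)$ is a function of $n$ and $\kappa(\Sigma)$ alone.

As in the known examples showing the optimality of Nekhoroshev's estimates, our unstable perturbations depend on $\varepsilon$. This is what is needed to contradict estimates which are uniform over perturbations of a given size. Whether the same drift times occur for $h+\varepsilon f$, with $f$ fixed and generic, is a harder question. Similarly, Theorem~\ref{thm2}(ii) uses the delays allowed in \eqref{driven}, and we do not claim that \eqref{dirS} is necessary for the smaller class of perturbations $F(\theta,I,u(t))$.

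Finally, the assumption $n\geq2$ is essential to the construction of Section~\ref{s4}, in which one degree of freedom provides the hyperbolicity and another one drifts. The stability arguments also work for $n=1$, with other constants. In that case, however, invariant tori may confine all motions, and we expect the necessary and sufficient condition to be weaker than \eqref{dir}.

\end{document}
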